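\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{pro}{section}
\numberwithin{lem}{section}
\numberwithin{rem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cur}[1]{[\![#1]\!]}

\title[The Hilbert--Haar Theorem in Higher Codimensions]
{The Hilbert--Haar Theorem and Area-Minimizing Graphs in Higher Codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a comparison principle for two minimal varieties of equal dimension and arbitrary codimension. It extends the Hilbert--Haar theorem to the minimal surface system: on a bounded convex domain, boundary data satisfying the bounded slope condition with constant at most one span exactly one minimal variety, and this variety is an analytic area-minimizing graph. We also show that every minimal graph over a ball with Lipschitz constant less than $1/\sqrt3$ is area-minimizing. Neither constant depends on the dimension or the codimension.
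\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain and let $\phi:\partial\Omega\to\R^m$ be a Lipschitz map with graph $\Gamma$. We look for an extension $f:\overline\Omega\to\R^m$ of $\phi$ whose graph $\Sigma$ is a minimal submanifold of $\R^n\times\R^m$. This is the Dirichlet problem for the minimal surface system
\begin{equation}\label{mss}
\sum_{i,j}g^{ij}\partial_i\partial_jf=0\ \text{ in }\Omega,\qquad f=\phi\ \text{ on }\partial\Omega,
\end{equation}
where $g_{ij}=\delta_{ij}+\langle\partial_if,\partial_jf\rangle$. A solution will always mean a solution in $C^2(\Omega)\cap C^0(\overline\Omega)$.

We begin with the classical condition on the data. We say that $\phi$ satisfies the \emph{bounded slope condition} with constant $L$ if, for each $x_0\in\partial\Omega$ and each unit vector $\xi\in\R^m$, there is $a\in\R^n$ with $|a|\le L$ such that
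\begin{equation}\label{bsc}
\langle\phi(x)-\phi(x_0),\xi\rangle\le\langle a,x-x_0\rangle\quad\text{for all }x\in\partial\Omega.
\end{equation}
When $m=1$, such data have a unique solution, which is $L$-Lipschitz and minimizes area. This is the Hilbert--Haar theorem. See Haar \cite{ha} and Rad\'o \cite{ra} for $n=2$, and Stampacchia \cite{st} and Miranda \cite{mi} for general $n$. Its proof rests on the comparison principle for scalar equations.

Lawson and Osserman \cite{lo} showed that the theorem is false for systems. Smooth data on a ball may have several solutions, an unstable solution, a singular Lipschitz weak solution, or no Lipschitz solution at all. On the positive side, Wang obtained the following existence theorem by the mean curvature flow. Here $|D\psi|=\sup_{|v|=1}|D\psi(v)|$ and $|D^2\psi|=\sup_{|v|=1}|D^2\psi(v,v)|$.

\medskip
\noindent{\bf Theorem} (\cite{wa2}, 2004). {\it Let $\Omega$ be a bounded convex $C^2$ domain of diameter $\delta$. If $\psi:\overline\Omega\to\R^m$ satisfies
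\begin{equation}\label{wang}
8n\delta\sup_\Omega|D^2\psi|+\sqrt2\sup_{\partial\Omega}|D\psi|<1,
\end{equation}
then \eqref{mss} has a smooth solution for $\phi=\psi|_{\partial\Omega}$.}
\medskip

Existence has since been proved on more general domains under other smallness conditions \cite{djx,lz}. Uniqueness theorems compare two solutions which are both assumed to have controlled singular values $\lambda_i$. Lee and Wang \cite{lw} proved uniqueness among distance decreasing maps, and other classes are treated in \cite{lot,lyz}. These results do not exclude a second solution with large gradient, or a minimal variety which is not a graph. As for area, small pieces of a smooth minimal submanifold are minimizing, see \cite{lm}. Tsai and Wang \cite{tw2} recently proved that a minimal graph is calibrated if
\begin{equation}\label{tsai}
\lambda_i\lambda_j\le\max\Big\{\frac1{(k-1)^2},\frac{\varepsilon}{k-1}\Big\}\quad\text{for }i\neq j,
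\end{equation}
where $k\ge2$ is the largest rank of $df$ and $\varepsilon>0$ is an absolute constant. They also indicate that their form requires a bound of order $1/k$.

To our knowledge, two questions have remained open. The first is whether the Hilbert--Haar theorem holds for systems when $L$ is below a universal constant. The second is whether a bound on $df$ that is independent of the rank forces a minimal graph, say over a ball, to minimize area. We answer both in the affirmative.

By a \emph{minimal variety with boundary in $\Gamma$} we mean a stationary $n$-varifold in $\R^{n+m}\setminus\Gamma$ with bounded support. It need not be rectifiable or orientable. We say that the graph $\Sigma$ of a Lipschitz solution is \emph{the only minimal variety spanning $\Gamma$} if
\begin{enumerate}
\item[(a)] every minimal variety with boundary in $\Gamma$ is a constant multiple of $\Sigma$, and
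\item[(b)] $\cur\Sigma$ has strictly smaller mass than any other compactly supported integral current with the same boundary.
\end{enumerate}
In particular, (a) implies that \eqref{mss} has no other solution.

\begin{thm}\label{thm1}
Let $\Omega\subset\R^n$ be a bounded convex domain. Suppose $\phi:\partial\Omega\to\R^m$ satisfies the bounded slope condition with constant $L\le1$. Then \eqref{mss} has a solution $f$ which is $L$-Lipschitz on $\overline\Omega$ and real analytic in $\Omega$. Its graph is the only minimal variety spanning $\Gamma$.
\end{thm}

\begin{rem}
Suppose each $x_0\in\partial\Omega$ lies on a sphere of radius $R$ enclosing $\Omega$, with inner unit normal $\nu$ at $x_0$. Then $|x-x_0|^2\le2R\langle x-x_0,\nu\rangle$ on $\overline\Omega$. By Taylor's formula, Theorem \ref{thm1} applies to $\phi=\psi|_{\partial\Omega}$ whenever
\[
R\sup_\Omega|D^2\psi|+\sup_{\partial\Omega}|D\psi|\le1 .
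\]
The factor $n$ in \eqref{wang} is absent. For example, $\psi=\frac14(x_1^2,\dots,x_n^2)$ on the unit ball is admissible in every dimension.
\end{rem}

The bounded slope condition forces $\phi$ to be affine on flat faces of $\partial\Omega$. The next theorem has no such restriction.

\begin{thm}\label{thm2}
Let $\Omega\subset\R^n$ be a bounded convex domain of diameter $\delta$, and let $\psi$ be an $\R^m$-valued $C^2$ map on a neighborhood of $\overline\Omega$. If
\[
L:=\tfrac32\,n\delta\sup_\Omega|D^2\psi|+\sup_\Omega|D\psi|\le1,
\]
then the conclusions of Theorem \ref{thm1} hold for $\phi=\psi|_{\partial\Omega}$.
\end{thm}

Since $\sup_\Omega|D\psi|\le\sup_{\partial\Omega}|D\psi|+\delta\sup_\Omega|D^2\psi|$, this hypothesis follows from \eqref{wang}. Thus Wang's solutions are unique without any assumption on the competitor, and they minimize area. Our last result assumes only a gradient bound on the solution.

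\begin{thm}\label{thm3}
Let $f$ be an $L$-Lipschitz solution of \eqref{mss} on a bounded convex domain $\Omega$, where $0<L<1$.
\begin{enumerate}
\item[(i)] If $B_r\subset\Omega\subset B_R$ for concentric balls and $L^2<r/(r+2R)$, then the graph of $f$ is the only minimal variety spanning $\Gamma$. When $\Omega$ is a ball, this holds for $L<1/\sqrt3$.
\item[(ii)] If $\Omega=B_1$ and $\rho=\sqrt{1-L^2}$, then the graph of $f$ over $B_\rho$ is the only minimal variety spanning its boundary.
\end{enumerate}
\end{thm}

\begin{rem}
By \cite{lo}, some bound on $L$ is necessary in Theorem \ref{thm1}. We do not know the best constants in our theorems. Theorem \ref{thm3} does not contain \eqref{tsai}, which allows one large singular value and any convex domain. We leave open whether every distance decreasing, or area decreasing, minimal graph over a convex domain minimizes area.
\end{rem}

We use the same tensor as Smoczyk, Tsui and Wang \cite{stw}. To carry a curvature estimate from codimension one to codimension two, they rewrote it and controlled the normal directions by the trace of the parallel tensor $S=dx^2-dy^2$ of \cite{tw1}. To extend the estimate of Haar and Rad\'o, we trace $S$ over two tangent planes at once. The resulting inequality, Proposition \ref{trace}, holds for \emph{all} pairs of $n$-planes. For this reason the comparison principle it yields requires no information about either variety.

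Doubling the variables and choosing a good pair of frames is a standard device, see \cite{il,an}. Maximizing a timelike separation is also used to prove uniqueness of maximal surfaces, for instance in \cite{ctt}. There the indefinite form is the ambient metric and both surfaces are spacelike by assumption. Here the ambient metric is Euclidean.

\section{Haar and Rad\'o's estimate in codimension one}

We recall the classical estimate, and then identify the term that must be controlled when $m>1$.

\begin{lem}[Haar, Rad\'o]\label{haar}
Let $f$ solve \eqref{mss} with $m=1$. If $|f(x)-f(x')|\le L|x-x'|$ for $x\in\overline\Omega$ and $x'\in\partial\Omega$, then $f$ is $L$-Lipschitz.
\end{lem}

\begin{proof}
For $h\in\R^n$, the function $f(x+h)-f(x)$ satisfies a linear elliptic equation without zeroth order term on $\Omega\cap(\Omega-h)$. It takes its maximum at a point where $x$ or $x+h$ lies in $\partial\Omega$. Hence it is at most $L|h|$.
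\end{proof}

To state this without reference to $f$, define the quadratic form
\[
\Phi_L(x,y)=|y|^2-L^2|x|^2,\qquad (x,y)\in\R^n\times\R^m .
\]
The lemma says that the inequality $\Phi_L(p-q)\le0$ propagates from $\Sigma\times\Gamma$ to $\Sigma\times\Sigma$. In any codimension we have the following formula.

\begin{lem}\label{second}
Let $M,M'\subset\R^{n+m}$ be smooth $n$-dimensional submanifolds with mean curvature vectors $H,H'$. Let $\{e_i\}$ and $\{e_i'\}$ be orthonormal bases of $T_pM$ and $T_qM'$, and let $\gamma_i,\gamma_i'$ be the geodesics with these initial velocities. Then
\begin{equation}\label{two}
\begin{split}
&\sum_i\frac{d^2}{ds^2}\Big|_{s=0}\Phi_L\big(\gamma_i(s)-\gamma_i'(s)\big)\\
&\qquad=\langle D\Phi_L(p-q),H-H'\rangle+2\sum_i\Phi_L(e_i-e_i').
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Use the chain rule, $\sum_i\ddot\gamma_i(0)=H$, and the same identity on $M'$.
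\end{proof}

At a critical point of $\Phi_L(p-q)$ with $p\ne q$, both tangent spaces are orthogonal to the nonzero vector $D\Phi_L(p-q)$. If $m=1$ they coincide, and the choice $e_i=e_i'$ removes the last sum. This is the infinitesimal form of the translation in Lemma \ref{haar}.

If $m>1$, the tangent spaces only lie in a common hyperplane, and the last sum can be negative for every choice of bases. Take
\[
T_pM=\R^n\times\{0\},\qquad T_qM'=\operatorname{span}(\partial_{y_1},\partial_{x_2},\dots,\partial_{x_n}).
\]
The $y$-components of the vectors $e_i-e_i'$ contribute $1$ to the sum, and their $x_1$-components contribute $-L^2$. Thus the sum is at most $1-L^2$. We show next that no such example exists when $L\le1$.

\section{Estimates in higher codimensions}

Let $\pi_1,\pi_2$ be the projections of $\R^n\times\R^m$ to its factors. As in \cite{tw1,stw}, set
\[
S(X,Y)=\langle\pi_1X,\pi_1Y\rangle-\langle\pi_2X,\pi_2Y\rangle=\langle X,\sigma Y\rangle,
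\]
where $\sigma(x,y)=(x,-y)$. For an $n$-plane $P$ and a symmetric bilinear form $B$, we write $\Tr_PB$ for the trace of $B|_P$ in the Euclidean metric. On the tangent plane of a graph,
\[
\Tr_PS=\sum_i\frac{1-\lambda_i^2}{1+\lambda_i^2}.
\]
This is the quantity used in \cite{stw}. If $p,q$ are nearby points of one submanifold and the frames are related by parallel transport, then $\sum_iS(e_i-e_i',e_i-e_i')$ is a difference version of the normal term $h_{\alpha ki}h_{\beta ki}S_{\alpha\beta}$ in their equation for $\Tr S$. They complete a square by using $\sigma^2=1$. We use the same identity, together with the fact that $\pi_1$ has rank $n$.

\begin{pro}\label{trace}
Any two $n$-planes $P,Q\subset\R^{n+m}$ have orthonormal bases $\{e_i\}$ and $\{e_i'\}$ such that
\begin{equation}\label{key}
\Tr_PS+\Tr_QS\le2\sum_iS(e_i,e_i').
\end{equation}
For these bases and $0\le L\le1$,
\begin{equation}\label{sign}
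\sum_i\Phi_L(e_i-e_i')\ge0 .
\end{equation}
\end{pro}

\begin{proof}
Apply the singular value decomposition to the Euclidean pairing between $P$ and $\sigma Q$. We obtain orthonormal bases $\{e_i\}$ of $P$ and $\{u_i\}$ of $\sigma Q$ with
\[
\langle e_i,u_j\rangle=c_i\delta_{ij},\qquad 0\le c_i\le1 .
\]
Put $e_i'=\sigma u_i$. Then $\{e_i'\}$ is an orthonormal basis of $Q$, and
\[
S(e_i,e_i')=c_i,\qquad S(e_i',e_i')=S(u_i,u_i).
\]
The $2n$ vectors $a_i=e_i+u_i$ and $b_i=e_i-u_i$ are mutually orthogonal, with $|a_i|^2=2(1+c_i)$ and $|b_i|^2=2(1-c_i)$. Define $\alpha_i,\beta_i\in[0,1]$ by
\[
|\pi_1a_i|^2=\alpha_i|a_i|^2,\qquad|\pi_1b_i|^2=\beta_i|b_i|^2,
\]
taking $\beta_i=0$ if $b_i=0$. The sum $\sum_i(\alpha_i+\beta_i)$ is the trace of the form $|\pi_1\,\cdot\,|^2$ over a subspace, so it is at most $n$. Since $S(X,X)=2|\pi_1X|^2-|X|^2$, the parallelogram law gives
\begin{align*}
\Tr_PS+\Tr_QS&=\sum_i\big(|\pi_1a_i|^2+|\pi_1b_i|^2\big)-2n\\
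&=2\Big(\sum_i(\alpha_i+\beta_i)-n\Big)+2\sum_ic_i(\alpha_i-\beta_i)\le2\sum_ic_i .
\end{align*}
This is \eqref{key}. Equivalently, $\sum_iS(e_i-e_i',e_i-e_i')\le0$. Now \eqref{sign} follows from
\[
\Phi_L(X)=-L^2S(X,X)+(1-L^2)|\pi_2X|^2 .\qedhere
\]
\end{proof}

The varieties we need to compare may be singular. Given a nonempty compact set $\Gamma$, we call $Z$ a \emph{minimal set with boundary in $\Gamma$} if $Z=\Gamma\cup\spt\|V\|$ for a minimal variety $V$ with boundary in $\Gamma$. Such a set is compact. The following maximum principle is well known, see \cite{as,wh}. We include its short proof.

\begin{lem}\label{max}
Let $Z$ be a minimal set with boundary in $\Gamma$. Suppose $F$ is $C^2$ near $p\in Z\setminus\Gamma$ and $F|_Z$ has a local maximum at $p$. Then there is an $n$-plane $P$ such that
\[
P\perp DF(p)\quad\text{and}\quad\Tr_PD^2F(p)\le0 .
\]
Moreover, $Z$ is contained in the convex hull of $\Gamma$.
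\end{lem}

\begin{proof}
We may assume $F(p)=0$. First we prove the trace inequality alone. If it fails for every $P$, replace $F$ by $F-|\cdot-p|^4$. On a small closed ball about $p$ which misses $\Gamma$, we then have $\Tr_PD^2F>0$ for all $P$, and $F<0$ on $Z\setminus\{p\}$. Let $\chi$ be a smooth nondecreasing function which vanishes on $(-\infty,-\epsilon]$ and is positive at $0$. For small $\epsilon$, the field $X=\chi(F)DF$ vanishes on a neighborhood of the intersection of $Z$ with the boundary of the ball. After a cutoff it is an admissible variation. Its divergence is
\[
\operatorname{div}_PX=\chi'(F)|\nabla^PF|^2+\chi(F)\Tr_PD^2F,
\]
where $\nabla^PF$ is the projection of $DF$ to $P$. This is nonnegative, and positive near $p$, contrary to stationarity.

For each $k>0$, the function $F+kF^2$ also has a local maximum on $Z$ at $p$. Hence there are planes $P_k$ with
\[
\Tr_{P_k}D^2F(p)+2k|\nabla^{P_k}F(p)|^2\le0 .
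\]
A subsequential limit as $k\to\infty$ is the required plane.

In particular, for any $a\in\R^{n+m}$ the function $|\cdot-a|^2$ takes its maximum over $Z$ on $\Gamma$. Thus every closed ball containing $\Gamma$ contains $Z$, which proves the last assertion.
\end{proof}

To replace Lemma \ref{second} we use the theorem on sums. For a set $O$ and $p\in O$, let $J_O(p)$ be the set of pairs $(a,X)$, with $a$ a vector and $X$ a symmetric matrix, such that
\[
\langle a,h\rangle+\tfrac12\langle Xh,h\rangle\ge-o(|h|^2)\quad\text{as }h\to0,\ p+h\in O.
\]
Let $\overline J_O(p)$ consist of the limits of elements of $J_O(p_k)$ with $p_k\to p$ in $O$. The next lemma is \cite[Theorem 3.2]{cil}, applied to the zero function on two sets.

\begin{lem}[Crandall, Ishii, Lions]\label{sums}
Let $O,O'\subset\R^{n+m}$ be locally compact. Suppose $\varphi$ is $C^2$ on $\R^{n+m}\times\R^{n+m}$ and $\varphi|_{O\times O'}$ has a local minimum at $(p,q)$. Put $B=D^2\varphi(p,q)$. For every $\eta>0$ there are symmetric matrices $X,Y$ with $(D_p\varphi,X)\in\overline J_O(p)$, $(D_q\varphi,Y)\in\overline J_{O'}(q)$ and
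\[
\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le B+\eta B^2 .
\]
\end{lem}

We can now prove the comparison principle.

\begin{pro}\label{comp}
Let $Z$ and $Z'$ be $n$-dimensional minimal sets in $\R^n\times\R^m$ with boundary in $\Gamma$ and $\Gamma'$ respectively, and let $0\le L\le1$. Then the maximum of $\Phi_L(p-q)$ over $Z\times Z'$ is attained on $(\Gamma\times Z')\cup(Z\times\Gamma')$.
\end{pro}

\begin{proof}
Put $O=Z\setminus\Gamma$ and $O'=Z'\setminus\Gamma'$. If the conclusion fails, then for small $\epsilon>0$ the function
\[
\varphi(p,q)=-\Phi_L(p-q)-\epsilon|p|^2
\]
takes its minimum over $Z\times Z'$ at some $(p,q)\in O\times O'$. Its Hessian $B$ satisfies
\[
B\big((e,e'),(e,e')\big)=-2\Phi_L(e-e')-2\epsilon|e|^2 .
\]
Choose $\eta>0$ with $\eta\|B\|^2<\epsilon$, and take $X,Y$ from Lemma \ref{sums}.

We claim that $\Tr_PX\ge0$ for some $n$-plane $P$. Let $(a_k,X_k)\in J_O(p_k)$ with $X_k\to X$. The function
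\[
p_k+h\longmapsto-\langle a_k,h\rangle-\tfrac12\langle X_kh,h\rangle-|h|^2/k
\]
has a local maximum on $Z$ at $p_k$. Lemma \ref{max} gives a plane $P_k$ with $\Tr_{P_k}X_k\ge-2n/k$, and the claim follows by compactness of the Grassmannian. Likewise $\Tr_QY\ge0$ for some $n$-plane $Q$.

Choose bases of $P$ and $Q$ by Proposition \ref{trace}, and evaluate the matrix inequality on the vectors $(e_i,e_i')$. We obtain
\[
0\le\Tr_PX+\Tr_QY\le-2\sum_i\Phi_L(e_i-e_i')-2n\epsilon+2n\eta\|B\|^2<0,
\]
a contradiction.
\end{proof}

\begin{rem}
Let $f,g$ be two $L$-Lipschitz solutions on $\Omega$, possibly with different boundary values, where $L<1$. Proposition \ref{comp} for $\Phi_1$ and the elementary inequality
\begin{equation}\label{elem}
(b+Lt)^2-t^2\le\frac{b^2}{1-L^2}\qquad(b,t\ge0)
\end{equation}
give $\sup_\Omega|f-g|\le(1-L^2)^{-1/2}\sup_{\partial\Omega}|f-g|$.
\end{rem}

\begin{rem}
Let $M_t,M_t'$ be smooth closed $n$-dimensional mean curvature flows in $\R^{n+m}$, and let $L\le1$. At a maximum of $\Phi_L(p-q)$ on $M_t\times M_t'$, formulas \eqref{two} and \eqref{sign} give $\langle D\Phi_L(p-q),H-H'\rangle\le0$. Hence the maximum is nonincreasing in $t$. This is an avoidance principle in arbitrary codimension.
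\end{rem}

Finally we need a regularity statement. For Lipschitz constant less than one it is contained in \cite{wa2}. We follow the blow-up argument of that paper and check that it covers the endpoint.

\begin{lem}\label{reg}
If the graph of a $1$-Lipschitz map $f:\Omega\to\R^m$ is an area-minimizing current, then $f$ is real analytic.
\end{lem}

\begin{proof}
We first consider a smooth minimal graph with singular values $\lambda_i\le1$. Write $h_{ijk}=\langle A(e_j,e_k),e_{n+i}\rangle$ for its second fundamental form in frames adapted to the singular value decomposition. Extend $h_{ijk}$ and $\lambda_i$ by zero so that all indices run up to $\max(n,m)$. The function $v=\prod_i(1+\lambda_i^2)^{1/2}$ satisfies the identity of \cite{fc,wa1}:
\begin{equation}\label{logv}
\begin{split}
\Delta\ln v&=|A|^2+\sum_{i,j,k}\lambda_i\lambda_jh_{ijk}h_{jik}\\
&=\sum_{i,j,k}\Big[(1-\lambda_i\lambda_j)h_{ijk}^2+\tfrac12\lambda_i\lambda_j(h_{ijk}+h_{jik})^2\Big]\ge0 .
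\end{split}
\end{equation}
If equality holds, then $h_{ijk}$ is skew in $i,j$ and symmetric in $j,k$. Hence $A=0$.

Now we turn to the graph of $f$. Its tangent cones, and their tangent cones in turn, are area-minimizing \cite[\S\S34--35]{si}. By the Arzel\`a--Ascoli theorem, each is the graph of an entire $1$-Lipschitz map, with multiplicity one. By Allard's theorem \cite{al}, a point with a planar tangent cone is regular.

Suppose there is a singular point. We take a tangent cone there, and then successive tangent cones at singular points outside the subspace of translation invariance. Each step enlarges this subspace. We arrive at a nonplanar cone $C$ which is invariant under translations in a subspace $W$ and is smooth off $W$. Since $C$ is a nonplanar graph, $\dim W<n$. If $\dim W=n-1$, then $C$ consists of two half-planes, and stationarity makes it a plane. Hence $\dim W\le n-2$, and $C\setminus W$ is connected because it is homeomorphic to $\R^n\setminus\pi_1W$.

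The function $v$ on $C\setminus W$ is invariant under dilations and under translations in $W$. It therefore attains its maximum. By \eqref{logv} and the strong maximum principle, $v$ is constant and $A=0$. Thus $C$ is a plane, a contradiction. It follows that $f$ is locally $C^{1,\alpha}$, and Morrey's theorem \cite{mo} shows that it is analytic.
\end{proof}

\section{Proof of Theorems}

Let $\cur\Gamma$ be the boundary of the graph of a Lipschitz extension of $\phi$ to $\overline\Omega$. By the theorem of Federer and Fleming, there is a mass minimizer $T$ among compactly supported integral currents with boundary $\cur\Gamma$, and its varifold is stationary off $\Gamma$ \cite[\S\S33--34]{si}. The constancy theorem gives
\begin{equation}\label{proj}
(\pi_1)_\#T=\cur\Omega .
\end{equation}

\begin{lem}\label{only}
Let $f:\overline\Omega\to\R^m$ be a Lipschitz extension of $\phi$ with graph $\Sigma$.
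\begin{enumerate}
\item[(i)] If a minimizer $T$ is supported in $\Sigma$, then $T=\cur\Sigma$.
\item[(ii)] If $f$ is a solution and $\Sigma$ contains every minimal set with boundary in $\Gamma$, then $\Sigma$ is the only minimal variety spanning $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $f$ to a Lipschitz map on $\R^n$ and put $G(x)=(x,f(x))$. In (i), the map $G\circ\pi_1$ is the identity on $\spt T$. By \cite[4.1.15]{fe} and \eqref{proj}, we get $T=G_\#(\pi_1)_\#T=\cur\Sigma$.

In (ii), part (i) applies to every minimizer, which gives property (b). Property (a) holds because a stationary $n$-varifold supported in a connected smooth $n$-dimensional submanifold is a constant multiple of it \cite[Theorem 41.1]{si}.
\end{proof}

The first two theorems reduce to a boundary estimate.

\begin{pro}\label{crit}
Let $0\le L\le1$. Suppose every minimal set $Z$ with boundary in $\Gamma$ satisfies
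\begin{equation}\label{cone}
|y-\phi(x_0)|\le L|x-x_0|\quad\text{for all }(x,y)\in Z,\ x_0\in\partial\Omega .
\end{equation}
Then the conclusions of Theorem \ref{thm1} hold.
\end{pro}

\begin{proof}
By \eqref{cone} and Proposition \ref{comp}, any two such sets $Z,Z'$ satisfy
\begin{equation}\label{all}
|y-y'|\le L|x-x'|\quad\text{for all }(x,y)\in Z,\ (x',y')\in Z'.
\end{equation}
Let $T$ be a minimizer and put $\Sigma=\Gamma\cup\spt T$. By \eqref{proj} and the convex hull property, $\pi_1\Sigma=\overline\Omega$. Taking $Z=Z'=\Sigma$ in \eqref{all}, we see that $\Sigma$ is the graph of an $L$-Lipschitz extension $f$ of $\phi$. Lemma \ref{only}(i) gives $T=\cur\Sigma$, so $f$ is an analytic solution by Lemma \ref{reg}.

Now let $Z$ be arbitrary and $(x,y)\in Z$. Then $x\in\overline\Omega$, and \eqref{all} with $(x',y')=(x,f(x))$ gives $y=f(x)$. Thus $Z\subset\Sigma$, and Lemma \ref{only}(ii) applies.
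\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $Z$ be a minimal set with boundary in $\Gamma$. Fix $x_0\in\partial\Omega$ and a unit vector $\xi$, and take $a$ from \eqref{bsc}. The inequality
\[
\langle y-\phi(x_0),\xi\rangle\le\langle a,x-x_0\rangle
\]
defines a half-space containing $\Gamma$. By Lemma \ref{max}, it holds on $Z$. Its right side is at most $L|x-x_0|$. Taking the supremum over $\xi$ gives \eqref{cone}, and Proposition \ref{crit} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm2}}
Put $\kappa=\sup_\Omega|D^2\psi|$ and $\beta=\sup_\Omega|D\psi|$. If $\kappa=0$, Theorem \ref{thm1} applies, so assume $\kappa>0$. Let $Z$ be a minimal set with boundary in $\Gamma$, and set $w(x,y)=y-\psi(x)$.

A point of $Z$ is a convex combination $(x,y)=\sum_jt_j(x_j,\psi(x_j))$ with $x_j\in\partial\Omega$. At this point
\[
w=\sum_jt_j\big(\psi(x_j)-\psi(x)-D\psi(x)(x_j-x)\big).
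\]
Since $n\delta\kappa\le2/3$, Taylor's formula gives
\begin{equation}\label{height}
|w|\le\frac{\kappa\delta^2}2\le\frac1{2n\kappa}\quad\text{on }Z.
\end{equation}

Fix $x_0\in\partial\Omega$ and let $\nu$ be the inner unit normal of a supporting hyperplane at $x_0$. Then $d(x)=\langle x-x_0,\nu\rangle$ lies in $[0,\delta]$ on $\overline\Omega$. As in \cite{wa2} we use a concave function of $d$ as a barrier, but here it must work for arbitrary tangent planes. Define
\[
b(d)=\tfrac32n\kappa\,d(\delta-d),\qquad F=|w|-b(d).
\]
Note that $F\le0$ on $\Gamma$ and that $\beta+|b'|\le L\le1$ on $[0,\delta]$.

We claim that $F\le0$ on $Z$. Otherwise $F$ has a positive maximum at a point of $Z\setminus\Gamma$. There $w\ne0$, so $F$ is $C^2$ nearby. Lemma \ref{max} gives an $n$-plane $P\perp DF$ with $\Tr_PD^2F\le0$. Write $\hat w=w/|w|$, and let $\omega(e)$ be the component of $dw(e)$ orthogonal to $\hat w$. We compute
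\begin{equation}\label{hess}
D^2F(e,e)=\frac{|\omega(e)|^2}{|w|}+3n\kappa\langle\pi_1e,\nu\rangle^2-\langle\hat w,D^2\psi(\pi_1e,\pi_1e)\rangle .
\end{equation}
Since $\dim P=n$, we can choose an orthonormal basis $\{e_i\}$ of $P$ with $\pi_1e_1=t\nu$ for some $t\in[0,1]$. Put $\omega=\omega(e_1)$. The condition $e_1\perp DF$ says that $dw(e_1)=tb'\hat w+\omega$. Therefore
\[
|\pi_2e_1|=|tD\psi(\nu)+tb'\hat w+\omega|\le t+|\omega|,
\]
and
\[
1=t^2+|\pi_2e_1|^2\le3t^2+2|\omega|^2 .
\]
We sum \eqref{hess} over the basis, discard the nonnegative terms for $i\ge2$, and use \eqref{height}. This yields
\[
\Tr_PD^2F\ge n\kappa\big(2|\omega|^2+3t^2\big)-\kappa(n-1+t^2).
\]
The right side is at least $\kappa(1-t^2)>0$ if $t<1$, and at least $2n\kappa$ if $t=1$. This contradiction proves the claim.

For $(x,y)\in Z$ we conclude that
\[
|y-\psi(x_0)|\le b(d)+\beta|x-x_0|\le\big(\tfrac32n\delta\kappa+\beta\big)|x-x_0| .
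\]
This is \eqref{cone}, and Proposition \ref{crit} applies. \qed

\subsection{Proof of Theorem \ref{thm3}}
We first prove (i). No boundary estimate is available here, so we shrink the competitor and use a continuity argument. After a translation, the balls are centered at the origin and $f(0)=0$. Let $Z$ be a minimal set with boundary in $\Gamma$. By Lemma \ref{max}, $\pi_1Z\subset\overline\Omega$. Define the continuous function
\[
\mu(s)=\max_{p\in Z,\ q\in\Sigma}\Phi_1(sp-q),\qquad0\le s\le1 .
\]
Choosing $q$ with $\pi_1q=s\pi_1p$ shows that $\mu\ge0$. Since $L<1$, we also have $\mu(0)=0$.

Fix $0<s<1$. The set $sZ$ is minimal with boundary in $s\Gamma$. By Proposition \ref{comp}, $\mu(s)$ is attained at a pair $p=(x,y)$, $q=(x',f(x'))$ with $p\in\Gamma$ or $q\in\Gamma$. Write
\[
t=|sx-x'|,\qquad\tau=|sy-f(x')|,\qquad\mu(s)=\tau^2-t^2 .
\]

Suppose $p\in\Gamma$. Then $y=f(x)$ and
\[
|sf(x)-f(sx)|\le s|f(x)-f(sx)|+(1-s)|f(sx)|\le2(1-s)LR .
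\]
Thus $\tau\le2(1-s)LR+Lt$, and \eqref{elem} gives
\begin{equation}\label{low}
\frac{\mu(s)}{(1-s)^2}\le\frac{4L^2R^2}{1-L^2}.
\end{equation}

Suppose instead that $q\in\Gamma$. By convexity, $\Omega$ contains the open ball of radius $(1-s)r$ about $sx$. Hence $\tau\ge t\ge(1-s)r>0$. Move $x'$ a small distance $\epsilon$ towards $sx$. The new point lies in $\overline\Omega$, and the value of $f$ changes by at most $L\epsilon$. Maximality implies
\[
\tau^2-t^2\ge(\tau-L\epsilon)^2-(t-\epsilon)^2 .
\]
Letting $\epsilon\to0$, we find $L\tau\ge t$. Therefore
\begin{equation}\label{high}
\frac{\mu(s)}{(1-s)^2}\ge\frac{(1-L^2)r^2}{L^2}.
\end{equation}

The hypothesis $L^2<r/(r+2R)$ says exactly that the constant in \eqref{low} is smaller than the constant in \eqref{high}. The function $\mu(s)/(1-s)^2$ is continuous on $[0,1)$, vanishes at $0$, and takes no value strictly between these constants. Hence \eqref{low} holds for all $s<1$, and $\mu(1)=0$. For $p=(x,y)\in Z$, the choice $q=(x,f(x))$ now gives $y=f(x)$. Thus $Z\subset\Sigma$, and Lemma \ref{only}(ii) proves (i).

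We turn to (ii). Let $\Gamma_\rho$ be the graph of $f$ over $\partial B_\rho$, and let $Z$ be a minimal set with boundary in $\Gamma_\rho$. We compare $Z$ with the whole graph $\Sigma$. Clearly $\Phi_1(p-q)\le0$ on $\Gamma_\rho\times\Sigma$. Next let $(x,y)\in Z$ and $|x'|=1$. By Lemma \ref{max}, $(x,y)=\sum_jt_j(x_j,f(x_j))$ is a convex combination with $|x_j|=\rho$. Hence
\[
|y-f(x')|^2\le L^2\sum_jt_j|x_j-x'|^2=L^2\big(|x-x'|^2+\rho^2-|x|^2\big).
\]
Using $|x-x'|\ge1-|x|$ and $\rho^2=1-L^2$, we obtain
\begin{align*}
|y-f(x')|^2-|x-x'|^2&\le L^2(\rho^2-|x|^2)-\rho^2(1-|x|)^2\\
&=-\big(|x|-\rho^2\big)^2\le0 .
\end{align*}
So $\Phi_1(p-q)\le0$ on $Z\times\Gamma$ as well. By Proposition \ref{comp}, the inequality holds on $Z\times\Sigma$. As before, $Z$ lies in the graph of $f$ over $\overline B_\rho$, and Lemma \ref{only}(ii) on $B_\rho$ finishes the proof. \qed

\end{document}
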